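\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{conv*}{Convention}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Comparing geometric types]{Comparing geometric types: orbital equivalence of pseudo-Anosov flows in polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}

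\begin{abstract}
Iakovoglou encoded every Markovian family of a pseudo-Anosov flow on a closed orientable 3-manifold by a finite object, a geometric type with cycles, and proved that this object determines the flow up to orbital equivalence. A flow has infinitely many such encodings, so his criterion is sufficient but not necessary. For pseudo-Anosov flows on closed 3-manifolds, with no assumption of orientability or transitivity, we prove that:
\begin{itemize}
\item one can decide in polynomial space whether two geometric types with cycles describe orbitally equivalent flows;
\item when they do, some orbital equivalence sends the boundary periodic orbits of one family to orbits of at most doubly exponential length in the other.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
A classification of pseudo-Anosov flows in dimension 3 should describe each flow by finite data and should tell when two descriptions give the same flow. Several approaches address one or both of these tasks.
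\begin{enumerate}
\item The topology of the manifold is used in \cite{BaFe} for Seifert and solvable manifolds, in \cite{BaFe1} for totally periodic flows, and in \cite{BaPa} to compare flows glued from the same pieces.
\item Most transitive flows are determined by the free homotopy classes of their periodic orbits \cite{BaFrMa}. This invariant is infinite.
\item A transitive flow on an orientable manifold is encoded by infinitely many veering triangulations. The drilling algorithm of \cite{PaSe} can certify that two of them come from the same flow.
\item Geometric types of Markov partitions classify Smale diffeomorphisms and pseudo-Anosov homeomorphisms of surfaces, and in those settings they can be compared algorithmically \cite{BoLa,Be,Cr}. Iakovoglou carried geometric types over to flows in \cite{Ia1,Ia}. In \cite{Ia1} he singles out their algorithmic comparison as one of the main missing steps.
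\end{enumerate}
This paper follows the last approach.

\subsection{Comparing geometric types with cycles}
All flows are topological pseudo-Anosov flows without 1-prongs, as in \cite{Ia}, on closed connected 3-manifolds. Anosov flows are included. Orbital equivalences preserve the direction of time. Our starting point is the following result.

\begin{theorem*}[{\cite[Theorem E]{Ia}}]
Two pseudo-Anosov flows on orientable manifolds that have Markovian families with equivalent geometric types with cycles are orbitally equivalent.
\end{theorem*}

On a non-orientable manifold, a geometric type records two signs for each subrectangle instead of one. The \emph{size} of a geometric type with cycles is its number of horizontal subrectangles plus the total length of its cycles.

\begin{thmA}
There is an algorithm with the following property. Given geometric types with cycles of Markovian families of two pseudo-Anosov flows, it decides whether the flows are orbitally equivalent, in space polynomial in the size of the two types.
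\end{thmA}

The answer depends only on the two types. So Theorem A contains the theorem above and extends it to non-orientable manifolds. We know of no earlier bound on the complexity of this problem.

A flow may have infinitely many essentially different self-equivalences; geodesic flows are examples. Thus an arbitrary orbital equivalence cannot be bounded in terms of the two types. A well chosen one can.

\begin{thmB}
There is a polynomial $q$ with the following property. Let $\cR_1,\cR_2$ be Markovian families of size at most $N$ of orbitally equivalent flows $\Phi_1,\Phi_2$. Then some orbital equivalence from $\Phi_2$ to $\Phi_1$ sends every boundary periodic orbit of $\cR_2$ to an orbit whose itinerary in $\cR_1$ has period at most $2^{2^{q(N)}}$.
\end{thmB}

Both results use a criterion that compares unrelated families.

\begin{defi*}[Informal]
A \emph{placement} of $\cR_2$ in the bifoliated plane of $\Phi_1$ is an equivariant copy of its rectangles in which predecessors and successors fit together as they do in $\cR_2$.
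\end{defi*}

\begin{thmC}
Suppose that $\Phi_1$ is not the suspension of a toral automorphism. Then $\Phi_1$ and $\Phi_2$ are orbitally equivalent if and only if each of $\cR_1,\cR_2$ has a placement in the bifoliated plane of the other flow. In that case every such placement is induced by an orbital equivalence.
\end{thmC}

See Definition \ref{d.placement} for details. A placement is the solution of a small system of equations in $\pi_1$ whose unknowns are itineraries (Section \ref{s.placements}). The solution given by an orbital equivalence may be arbitrarily long, but it has two special features. Its itineraries have very few subwords (Section \ref{s.corners}), and its equations hold because these itineraries run side by side in pairs (Section \ref{s.ladders}). We use these features to describe the solution one scale at a time, with polynomial memory (Section \ref{s.solving}).

Several ideas are borrowed. Guessing a solution scale by scale is how Plandowski \cite{Pl} and Je\.z \cite{Je} solve word equations, and word equations were applied to curves on surfaces in \cite{SSS}. Our cuts are a variant of the synchronizing sets of \cite{KK}, and our critical heights form a string attractor in the sense of \cite{KP}. Lemma \ref{l.side} is a form of the arboral satisfaction of \cite{DHIKP}. The corner condition comes from \cite{BeIa}.

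We do not know whether the problem lies in NP, nor whether one exponential suffices in Theorem B.

\section{Preliminaries}

\begin{conv*}
The sizes of the given families are at most $N$. The letter $K$ denotes a number bounded by a universal polynomial in $N$, and may change from one occurrence to the next. \emph{Few} means at most $K$, and \emph{short} means of length at most $K$. When we modify a family, we increase $N$ polynomially without comment.
\end{conv*}

\subsection{Markovian families and their graphs}
Fix a pseudo-Anosov flow on $M$, with bifoliated plane $\cP$ and group $G=\pi_1(M)$. Stable leaves are drawn horizontally. For a periodic point $\delta$, the elements that fix $\delta$ and each of its quadrants form an infinite cyclic group. Let $h_\delta$ be the generator that expands the stable leaf. We use two standard facts.
\begin{enumerate}
\item[(P1)] A stable and an unstable leaf meet at most once, and a leaf contains at most one periodic point \cite[Sections 2 and 3.3]{Ia}. Hence a non-trivial element cannot fix two distinct points $x,y$ with $\mathcal F^s(x)\cap\mathcal F^u(y)\ne\emptyset$.
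\item[(P2)] Two points $\delta,\delta'$ fixed by the same non-trivial element are joined by a chain of lozenges (\cite{Fe}, see also \cite{BaMa}). An element fixing one corner and its quadrants fixes the whole chain. Hence $h_{\delta'}=h_\delta^{\pm1}$.
\end{enumerate}

Write $A\preceq B$ if $A\cap B$ is a horizontal subrectangle of $A$ and a vertical subrectangle of $B$. Unlike \cite{Ia}, we allow trivial subrectangles. In a given family, $B$ is a \emph{successor} of $A$, and $A$ a \emph{predecessor} of $B$, if $A\prec B$ with no rectangle in between. We then call $A\cap B$ a \emph{tile}.

\begin{defi}
A \emph{Markovian family} is a $G$-invariant set $\cR$ of rectangles, finite modulo $G$, such that:
\begin{enumerate}
\item two rectangles whose interiors meet are comparable;
\item each rectangle is divided into finitely many tiles by its successors, and also by its predecessors, and if $A\prec B$ then a finite sequence of successors leads from $A$ to $B$;
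\item every germ of a quadrant lies in some rectangle, and every infinite sequence of successors, or of predecessors, intersects in a segment.
\end{enumerate}
\end{defi}

The families of \cite{Ia} have these properties, by Sections 3.2 and 4.1 of that paper. If $M$ is not orientable, apply those results to the orientation preserving subgroup.

Let $Y$ be the directed graph with vertex set $\cR$ and an edge from each rectangle to each of its successors. There is at most one directed path between two vertices. The group $G$ acts freely on $Y$, and we put $H=Y/G$. We regard directed paths as words in the edges of $H$. A \emph{frame} of a rectangle is an orientation of each of its two foliations. The \emph{geometric type} consists of $H$, the orders of the incoming and outgoing edges at each vertex, and two signs per edge that compare the chosen frames of its ends.

A \emph{cutting segment} of a rectangle is the common side of two adjacent horizontal tiles or of two adjacent vertical tiles. A \emph{germ} is a germ of a quadrant at some point. The rectangles containing a germ form a bi-infinite directed path, its \emph{line}. Every bi-infinite directed path is the line of a germ at a unique point. If $A\prec gA$, then $g$ fixes a point of $A\cap gA$, and the path from $A$ to $gA$ lies on a line of that point. By the theorem of Fine and Wilf, two distinct periodic lines share fewer edges than the sum of their periods.

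Let $X=X(\cR)$ be the closed set of points that are interior to no rectangle. Let $\Gamma=\Gamma(\cR)$ be the set of its periodic points, the \emph{boundary periodic points}. It contains the singular points and every periodic point on the boundary of a rectangle \cite[Section 5]{Ia}. The \emph{corner condition} says that a point of $\Gamma$ is a corner of every rectangle containing it.

\begin{lemm}\label{l.cut}
The tiles of $\cR$ form a Markovian family. Let $Z$ be an invariant set of periodic points, with few points in each rectangle. Cut each rectangle along both leaves of every point of $Z\cup\Gamma$ that it contains. The pieces form a Markovian family with few orbits of edges, which satisfies the corner condition.
\end{lemm}
\begin{proof}
Two overlapping tiles come from edges of one line, so they are comparable. Now let $A\prec B$. If the unstable leaf of a point of $B$ crosses $A$, then this point lies in $A$. If the stable leaf of a point of $A$ crosses $B$, then this point lies in $B$. So a piece of $A$ precedes every piece of $B$ that it overlaps. In both constructions, the other axioms are inherited from $\cR$. Each side of a piece lies on a leaf of a point of $Z\cup\Gamma$, which gives the corner condition by (P1).
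\end{proof}

The relative positions of periodic points in a rectangle are read from their itineraries. So the new geometric type is computed in polynomial time. The same is true of the cycles: replace each rectangle by the appropriate piece, and join adjacent pieces through the first rectangle that crosses the far end of their common side. \emph{From now on, all families satisfy the corner condition.} A \emph{spiral} is a subpath of a line of a point of $\Gamma$.

\begin{lemm}\label{l.basic}
\begin{enumerate}
\item For $\gamma\in\Gamma$, the element $h_\gamma$ shifts each line of $\gamma$ by at most $4N$ edges. If the rectangles of a directed path all have a stable (resp. unstable) side on one leaf, then all but the first (resp. last) $2N$ of them form a spiral about the periodic point of that leaf.
\item $X$ is the set of corners of tiles. In particular it has few orbits.
\item Consider two germs on the same side of a stable (resp. unstable) segment. If no point of $\Gamma$ separates them, their lines have the same future (resp. past).
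\end{enumerate}
\end{lemm}
\begin{proof}
(1) There are at most $4N$ orbits of rectangles with a chosen corner. Passing to the successor that contains a chosen stable side defines a self-map of a set with at most $2N$ elements. Its cycles give periodic points on those sides.

(2) A rectangle overlapping the tile $A\cap B$ is $\preceq A$ or $\succeq B$, so its interior contains no corner of the tile. Conversely, let $x\in X$. Along a line of $x$, lying on a stable side passes to successors, and lying on an unstable side passes to predecessors. Both occur, since otherwise (1) would contradict the corner condition. So $x$ is a corner of a tile of this line.

(3) Finitely many rectangles cover that side of the segment. If the futures were not all equal, the descendants of two adjacent ones would never overlap. Their common endpoint would then lie on an unstable side of every rectangle of a line. By (1), it would belong to $\Gamma$.
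\end{proof}

\subsection{Stars and cycles}
Let $\sigma$ be a separatrix of $\gamma\in\Gamma$. Consider the edges whose tile has a side on $\sigma$. The rectangles with a side on $\sigma$ form two trees, and each tree stays within $2N$ of a line of $\gamma$. The remaining vertices have a cutting segment on $\sigma$ and are joined to both trees. These cutting segments divide $\sigma-\{\gamma\}$ into intervals. Two consecutive ones, together with the two trees, form a short loop that we call a \emph{corner loop}.

The \emph{star} of $\gamma$ is the union of these subgraphs over all separatrices. A \emph{star loop} is a closed path in a star. It is \emph{simple} if it consists of few spirals and few other edges. A \emph{cycle} around $\gamma$ is a star loop that visits rectangles $B_1,\dots,B_{2p}$ on the successive lines of $\gamma$, and goes from each one to the next in the subgraph of the separatrix between them. The cycles of \cite[Section 11]{Ia} have this form. We keep one for each orbit in $\Gamma$, together with its translates.

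Up to conjugation, the loops in a star are generated by its corner loops and one cycle. The quotient of the star by $\Stab(\gamma)$ has few vertices and can be read from the geometric type. A closed path in this quotient lifts to a closed path exactly when its image $\chi$ in $\Stab(\gamma)\cong\Z$ is zero. Up to a scalar, $\chi$ is the only cohomology class that vanishes on the corner loops and the cycle. So it is computed by linear algebra.

Along an edge of a star, the far end of the side or cutting segment moves on $\sigma$ by at most one fundamental domain of $h=h_\gamma$. Indeed, a rectangle that overlaps its image by $h$ contains $\gamma$, so off the lines a side spans at most one fundamental domain. On a line, the predecessor that lies on the line already covers all but the last fundamental domain. In particular, the sides of $B_i$ and $B_{i+1}$ on their common separatrix differ by at most $N$ fundamental domains. It follows that
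\begin{equation}\label{e.level}
\text{a short path in a star with both ends on one line has ends at most $K$ apart on it.}
\end{equation}

\subsection{Blocks and curves}
Given a cycle around $\gamma$, let $\Pi$ be the standard polygon centred at $\gamma$ that extends along each separatrix as far as the shorter of the two adjacent sides of the $B_i$. It lies in $\bigcup B_i$, and its interior contains each $h^{-N-1}B_i\cap h^{N+1}B_i$.

A \emph{block} is a rectangle of $\cR$ or one of these polygons. The interiors of the blocks cover $\cP$. A block that contains two adjacent sides of a rectangle of $\cP$ contains that rectangle.

A block containing a germ has a \emph{position} on the line of that germ: the block itself if it is a rectangle, and the appropriate $B_i$ otherwise. We say that the rectangles of a line are \emph{attached} to it, and that $\Pi$ is attached to every line containing both $h^{-N-1}B_i$ and $h^{N+1}B_i$ for some $i$. By \eqref{e.level}, two polygons around $\gamma$ that are $d$ periods apart on one line of $\gamma$ are $d\pm K$ periods apart on every line, and their extents differ by $d\pm K$ fundamental domains.

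\begin{lemm}\label{l.blocks}
\begin{enumerate}
\item Suppose that two blocks $U,U'$ contain the same side of a leaf segment with no point of $\Gamma$ in its interior. If $U$ is not later than $U'$ on the line of one end, then it is at most $K$ later on the line of the other end.
\item There is $D\le K$ with the following property. For every germ $\xi$ and every position $i$ on its line, there is an attached block $V$ at a position in $[i-D,i+D]$ whose interior contains:
\begin{itemize}
\item every stable segment issued from $\xi$ that lies in a block at a position $<i-D$;
\item every unstable segment issued from $\xi$ that lies in a block at a position $>i+D$.
\end{itemize}
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Either a block has the same position on both lines, or it is a polygon and one of its separatrices cuts the segment into two parts, each contained in a rectangle. There is at most one such separatrix, because overlapping rectangles are comparable. Positions of the second kind all lie on one side of the common part of the two lines. The remark before the lemma concludes.

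(2) We treat stable segments. Take $D_1\le K$ large and $D=10D_1$. Suppose that a segment issued from $\xi$ lies in a polygon around $\gamma'$. By Lemma \ref{l.basic}(1), it lies in every rectangle that comes more than $2N+1$ steps after the line of $\xi$ has left the line of $\gamma'$.

Suppose first that $[i-D,i+D]$ contains a spiral of length $D_1$, about $\gamma$. Let $V$ be a polygon attached near its middle. An earlier polygon around $\gamma$ has smaller stable extents than $V$. For any other earlier block, the segment lies in one of the first $20N$ rectangles of the spiral, since distinct lines of $\Gamma$ share fewer than $8N$ edges. In both cases the segment lies in $\Int V$.

Otherwise, let $V$ be the rectangle at position $i$. The segment lies in the rectangle at position $i-2D_1$. By Lemma \ref{l.basic}(1), both unstable sides move between $i-2D_1$ and $i$, and both stable sides move between $i$ and $i+2D_1$. So the segment lies in $\Int V$.
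\end{proof}

A \emph{curve} is a sequence of germs in which consecutive germs are as in Lemma \ref{l.basic}(3); the segment may be reduced to a point. One should picture a polygonal curve pushed slightly off the leaves along which it runs. The lines of consecutive germs meet. So, given a rectangle on the first line and one on the last, a curve defines a path in $Y$ that is unique up to backtracking. A closed curve defines a loop.

\begin{lemm}\label{l.loops}
Consider a closed curve with few germs that lies in a block, or runs along the two leaves of a periodic point. Its loop is freely trivial or conjugate to a simple star loop. Moreover, $G$ is the quotient of $\pi_1(H)$ by the corner loops and the cycles.
\end{lemm}
\begin{proof}
In a rectangle of $\cR$, all lines pass through one vertex and the loop is trivial. In the other cases, every line meets a line of the periodic point $\gamma$ concerned. If $\gamma\notin\Gamma$, there is only one such line and the loop is trivial. If $\gamma\in\Gamma$, the path changes line only when the curve crosses a separatrix. It does so inside the star, through two spirals and at most $4N+2$ other edges.

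Every loop of $Y$ is the loop of a closed curve. Subdivide a null-homotopy of this curve into closed curves contained in blocks. This writes the loop as a product of conjugates of star loops.
\end{proof}

\section{The corners of one family seen from another}\label{s.corners}
Fix two Markovian families $\cR$ and $\cS$ in the same plane $\cP$. Our goal is to show that the corners of $\cS$ have very restricted itineraries in $\cR$, however far apart the two families are.

\subsection{Counting itineraries}

\begin{lemm}\label{l.side}
Let $E$ be any rectangle of $\cP$, and let $\sigma$ be a stable leaf of $E$. Suppose that $E$ contains points of $X(\cS)$ strictly above and strictly below $\sigma$. Then an unstable side of some tile of $\cS$ lies in $E$ and meets $\sigma$.
\end{lemm}
\begin{proof}
Take an $\cS$-line of a point $z\in\sigma\cap\Int E$. Its late rectangles stay between the top and the bottom of $E$. If all its rectangles do so, the early ones lie in $E$ and we are done.

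Otherwise there is an edge $A\to B$ where $B$ does so and $A$ does not. Say that $A$ extends beyond the top of $E$. Let $x\in X(\cS)\cap E$ lie above $\sigma$. Since $x\notin\Int A$, an unstable side of $A$ lies weakly between the unstable leaves of $z$ and $x$. The corresponding side of $A\cap B$ has the required properties.
\end{proof}

Let $\cL=\cL(\cR,\cS)$ be the set of words read on finite parts of the $\cR$-lines of the points of $X(\cS)\cup\Gamma(\cR)$, together with the edges of $H$. A \emph{run} in a word is a subword that is at least twice as long as its least period and cannot be extended with that period.

\begin{lemm}\label{l.language}
The set $\cL$ contains at most $Kn$ words of length $n$. For each primitive cyclic word $u$, few words occur as runs of period $u$ in the interior of words of $\cL$.
\end{lemm}
\begin{proof}
A word is \emph{right-special} if it has two extensions to the right in $\cL$. We claim that all right-special words are suffixes of few left-infinite words. This is clear for spirals and for the empty words.

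For any other right-special word $A_0\cdots A_n$, the rectangle $E=A_0\cap A_n$ contains two germs at points of $X(\cS)$ that lie in different successors of $A_n$. Either one of these points lies on a cutting segment of $A_n$, or Lemma \ref{l.side} gives a side of a tile of $\cS$ that lies in $E$ and meets a cutting segment. In both cases we find two germs in $E$, based at one point of $X(\cS)$ or at the two ends of a side of a tile, whose lines separate at $A_n$. There are few orbits of such pairs, and our word is a suffix of their common past. This proves the claim. The same holds for left-special words.

The number of words therefore grows by at most $K$ when the length grows by one. Now let $r$ be a run of period $u$, preceded by a letter $a$. The prefix of $r$ of length $|u|$ is left-special, so there are few choices for $a$ and this prefix. For each choice, $ar$ is right-special unless $r$ is the longest such run. Finally, a left-infinite word has only one suffix of the form $ar$.
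\end{proof}

\subsection{Hinges}
Let $\nu$ be an integer. A periodic point $\delta$ is a \emph{hinge} of $\cS$ if it lies in the interior of some $Q\in\cS$ and has the following property: two quadrants of $\delta$ that are adjacent along a stable separatrix both contain in their interior a point of $X(\cR)\cap Q\cap h_\delta^{\nu}Q$. The same then holds, with $\nu-1$ in place of $\nu$, for every rectangle of $\cS$ containing $\delta$.

\begin{lemm}\label{l.hinges}
For a suitable $\nu\le K$, each rectangle of $\cS$ contains at most two hinges.
\end{lemm}
\begin{proof}
Suppose that $Q$ contains two hinges $\delta,\delta'$ whose distinguished separatrices both point to the right. We may assume that $\delta'$ lies in the upper right quadrant of $\delta$. Let $\pi,\pi'$ be the numbers of edges by which $h=h_\delta$ and $h'=h_{\delta'}$ shift their $\cS$-lines. Assume first that $1/(4N)\le\pi/\pi'\le4N$.

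On the open upper right quadrant of $\bigcup_j h^jQ$, choose product coordinates $(a,b)$ in which $Q=\{a\le0,\ b\le0\}$ and $h(a,b)=(a+1,b-1)$. Call $-a-b$ the \emph{level} of a point. The $\cS$-lines of a point of level $\lambda$ follow that of $\delta$ for $\lambda\pm2$ periods.

Some point of $X(\cR)\cap Q$ has level at least $\nu-1$. Another point of $X(\cR)$ lies in $h'^{-j}Q\cap h'^{j}Q$, where $j=\lfloor(\nu-1)/2\rfloor$. The lines of $\delta$ and $\delta'$ share fewer than $\pi+\pi'$ edges. So, for $\nu$ large, this second point lies in our quadrant and has level at most $4N+5$.

The levels of the points of $X(\cR)$ in this quadrant of $Q$ form a closed set with no gap longer than $1$. Indeed, take points $x,y$ whose levels bound a longer gap, with $x$ of higher level. Some $h^kx$ lies strictly below and to the left of $y$. The rectangle that they span contains no other point of $X(\cR)$, and this contradicts Lemma \ref{l.side} applied to $\cR$.

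We obtain at least $(\nu-4N)/5-3$ runs of different lengths and of the same period in $\cL(\cS,\cR)$. For $\nu$ large, this contradicts Lemma \ref{l.language}.

Apply this first to two hinges in the same $G$-orbit, for which $\pi=\pi'$. It shows that one period of the line of a hinge never contains two equivalent framed rectangles. So $\pi\le4N$ for every hinge, and our assumption always holds.
\end{proof}

Fix this $\nu$. If we cut $\cS$ along its hinges, the new family has no hinge, because a hinge of a piece of $Q$ is a hinge of $Q$.

\begin{lemm}\label{l.branch}
Suppose that $\cS$ has no hinge. Let $z$ be a germ of $Q\in\cS$ on the left side of $Q$. Let $A_0\cdots A_m$ be a part of the $\cR$-line of $z$ such that the right side $e_i$ of every $A_i$ lies in $\Int Q$.
\begin{enumerate}
\item Every spiral of length at least $4N$ in this path is about a point of $\Int Q$.
\item If the path contains no spiral of length $L$, then $m$ is bounded by a polynomial in $N$ and $L$.
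\end{enumerate}
\end{lemm}
\begin{proof}
Give the $A_i$ the frame of $Q$. Suppose that $i<j$ and $A_j=g_{ij}A_i$ as framed rectangles. Both $Q$ and $g_{ij}Q$ contain $e_j$ in their interior. So they are comparable, and $g_{ij}$ fixes a point of $Q$. It also fixes a point of $A_i\cap A_j$, whose stable leaf crosses $e_j$. By (P1) these are the same point, and by the corner condition it lies in $\Int Q$. This proves (1).

It also shows that $Q\prec g_{ij}Q$. Let $Q=Q_0,Q_1,\dots$ be the forward $\cS$-line of $z$. Then $g_{ij}Q=Q_{t(i,j)}$ for some $t(i,j)>0$. If $A_i,A_j,A_k$ are equivalent, then $g_{ik}=g_{jk}g_{ij}$, and so
\[
t(i,k)=t(i,j)+t(j,k),\qquad g_{jk}Q_r=Q_{r+t(j,k)}\quad\text{for }0\le r\le t(i,j).
\]

We claim that $t(i,k)<\nu\,t(j,k)$ whenever $k-j\ge L$. Otherwise $e_k\subset Q\cap Q_{t(i,k)}\subset Q\cap g_{jk}^{\nu}Q$. The fixed point of $g_{jk}$ is not in $\Gamma(\cR)$, because $A_j\cdots A_k$ is not a spiral. So it lies in $\Int A_k$, and the two ends of $e_k$ make it a hinge. This proves the claim.

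Choose equivalent indices $i_0<\dots<i_l$, at least $L$ apart, with $l\ge m/(4NL)-2$. By the claim, the numbers $T_b=t(i_0,i_b)$ satisfy $T_b>(1+1/\nu)T_{b-1}$.

On the other hand, put $\tau(j)=t(i,j)$, where $i$ is the first index equivalent to $j$ and $t(j,j)=0$. If the framed edges leaving $A_j$ and $A_k$ are equivalent, then $g_{jk}=g_{j+1,k+1}$, and hence $\tau(j+1)-\tau(j)=\tau(k+1)-\tau(k)$. So $T_b$ is a fixed linear function of the vector in $\Z^{4N}$ that counts the framed edges between $i_0$ and $i_b$. These vectors have entries at most $m$. By Cramer's rule, any $4N+1$ of the $T_b$ satisfy a non-trivial integer relation with coefficients at most $(4Nm)^{4N}$. Together with their exponential growth, this gives $l\le K\log(Nm)$, which proves (2).
\end{proof}

\section{Ladders}\label{s.ladders}
We keep $\cR$, $\cS$ and $\cL$, and assume that $\cS$ has no hinge. Lines, blocks and loops all refer to $\cR$. We will show that the boundary of a rectangle of $\cS$ closes up in $Y$ for local reasons.

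\begin{defi}
A loop is \emph{elementary} if it is freely equal to a product of at most ten conjugates of star loops. A \emph{ladder} consists of two directed paths, its \emph{sides}, and a sequence of short paths joining them, its \emph{rungs}. The ends of the rungs move monotonically, by at most one edge at a time, from one end of each side to the other. Any two consecutive rungs must bound an elementary loop. The \emph{loop of the ladder} is formed by its sides and its two extreme rungs.
\end{defi}

The two sides may have opposite directions. Fix a power of two $C\le2^K$ that exceeds the number of paths issued from a vertex whose length is allowed for a rung. Put $n_0=4C^2$.

A \emph{weighted word} is a word in which each letter $c$ has an integer weight $w(c)\in[1,C]$. We replace $c$ by $w(c)$ numbered copies, and measure lengths and periods in the resulting word. Its subwords are called \emph{windows}. Edges of $H$ always have weight $C$. A weighted word is \emph{tame} if:
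\begin{itemize}
\item it has at most $Kn$ distinct windows of length $n$, for every $n\ge n_0$;
\item for each primitive cyclic word, it has few distinct runs of that period and of length at least $n_0$.
\end{itemize}
By Lemma \ref{l.language}, the words of $\cL$ are tame.

\begin{defi}
A ladder with sides in $\cL$ is \emph{tame} if its sides are obtained from one word $r$ by two substitutions $f_1,f_2$, each read in direct or reverse order, and $r$ has few weightings $r^0,\dots,r^m$ such that the following hold.
\begin{enumerate}
\item[(L1)] Each $r^j$ is tame, and consecutive weightings differ by a factor at most $2$. The maps $f_1$ on $r^0$ and $f_2$ on $r^m$ change lengths $\ge n_0$ by a factor between $1/K$ and $K$.
\item[(L2)] There is a rung between any two consecutive letters. Away from the ends, its projection to $H$ is determined by the window of radius $n_0$ in $r^0$.
\item[(L3)] Let $n\ge n_0$. Suppose that $f_1$ sends a subword of $r^0$ to a word of period at most $n$. After deleting $Kn$ at each end, this subword is periodic, and its period is sent to one or two periods. The same holds for $f_2$ and $r^m$.
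\end{enumerate}
A loop is \emph{tame} if it is freely equal to a product of few conjugates of loops of tame ladders.
\end{defi}

For instance, two equal words of $\cL$ form a tame ladder with trivial rungs, and a short star loop is a tame ladder with trivial sides.

\begin{lemm}\label{l.simple}
Simple star loops are tame.
\end{lemm}
\begin{proof}
The translates by $h_\gamma$ of a part of a cycle are the rungs of a ladder between any line of $\gamma$ and the first one. Its finite parts are tame, with $r$ a power of one letter. Using these ladders, move all the spirals of the loop to the first line. The remaining parts of the loop are short. By \eqref{e.level}, each of them differs from a segment of that line by a short star loop. What is left lies in a line, so it is freely trivial.
\end{proof}

\begin{prop}\label{p.rectangle}
For every $Q\in\cS$, the loop of the curve formed by the four corner germs of $Q$ is tame.
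\end{prop}
\begin{proof}
Write $Q=[0,1]^2$, and call $[0,1]\times J$ the \emph{strip} over $J$. Every height has a neighbourhood whose strip lies in a block. This is clear if the horizontal segment at that height contains a point of $\Gamma$. Otherwise it follows from Lemmas \ref{l.basic}(3) and \ref{l.blocks}(2). The loop around a strip contained in a block is tame, by Lemmas \ref{l.loops} and \ref{l.simple}.

Let $s_-$ be the supremum of the $s$ for which the strip over $[0,s]$ lies in a block. Define $s_+$ symmetrically from the top. It remains to deal with the heights in $(s_-,s_+)$, and we may discard small neighbourhoods of few heights.

\medskip
\emph{Step 1: short rungs.}
Let $s\in(s_-,s_+)$ be \emph{generic}, meaning not on a leaf of $\Gamma$. Let $z_s,z'_s$ be germs of $Q$ at $(0,s)$ and $(1,s)$. Let $\xi_0,\xi_1$ be the lower and upper left corner germs. On the line of $z_s$, let $v(s)$ be an earliest block containing $[z_s,z'_s]$, and let $a_i(s)$ be a latest block containing $[z_s,\xi_i]$. We compare blocks by their positions on this line.

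We have $a_i(s)\le v(s)+2D+2$. Otherwise Lemma \ref{l.blocks}(2) would give a block containing both segments, hence the whole strip below or above $s$.

We also have $v(s)\le\max_i a_i(s)+K$. Indeed, the rectangles strictly between these two positions have their right sides in $\Int Q$, so Lemma \ref{l.branch} applies to them. Suppose that they contain a long spiral, about $\gamma\in\Int Q$. The polygons attached along it contain $z_s$, but none of the three segments. So their right halves lie in $Q$. If the spiral is longer than a suitable $L\le K$, then $h_\gamma^kB_i\subset Q$ for both right quadrants and for $\nu+1$ consecutive values of $k$. The far corners of these rectangles make $\gamma$ a hinge. Hence there is no such spiral, and Lemma \ref{l.branch}(2) gives the bound.

Let $s_c$ be the supremum of the $s$ with $a_0(s)\ge a_1(s)$. Suppose that $s<s'$ and $a_0(s')\ge a_1(s')$. The blocks $a_1(s)$ and $a_0(s')$ both contain $[z_s,z_{s'}]$, and the first is not later than the second on the line of $z_{s'}$. By Lemma \ref{l.blocks}(1), $a_1(s)\le a_0(s)+K$. So $v(s)$ is within $K$ of $a_0(s)$ for $s<s_c$, and within $K$ of $a_1(s)$ for $s>s_c$.

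Argue in the same way on the right. By Lemma \ref{l.blocks}(1), we may use the same block $v(s)$ there. Discard the two threshold heights. On each remaining interval there are a fixed left corner $\xi$ and a fixed right corner $\eta$ whose blocks $a(s)$ and $b(s)$ are within $K$ of $v(s)$.

We now build a short path from the line of $\xi$ to the line of $\eta$. It crosses $a(s)$, follows the line of $z_s$, crosses $v(s)$, follows the line of $z'_s$, and crosses $b(s)$. A polygon is crossed along its cycle. This path differs from the path of the curve $(\xi,z_s,z'_s,\eta)$ by at most three conjugates of simple star loops.

\medskip
\emph{Step 2: the ladder.}
We describe the construction when $\xi$ is the lower left corner; the other corners are symmetric. Let $(A_i)$ be the line of $\xi$. Let $T_i$ be the highest stable leaf reached above $\xi$ by a block attached at a position $\ge i$. Then $T_i$ is non-increasing. By Lemma \ref{l.blocks}(2), $T_{i+2D+1}<T_i$, and $T_i$ depends only on the framed path $A_{i-4D}\cdots A_{i+4D}$.

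Call this framed path a \emph{tick} of $Q$, of height $T_i$, if $T_i$ crosses $\Int Q$ and the upper right corner of $A_i$ lies in $\Int Q$. The ticks correspond to an interval of values of $i$. If $T_i\in(s_-,1)$ and the path is not a tick, then $A_i$ contains the bottom side of $Q$. In that case $T_{i+2D+2}\le s_-$ by Lemma \ref{l.blocks}(2). So this happens for few heights, and we discard them. Define the ticks of $\eta$ in the same way.

The last $i$ with $T_i>s$ is within $K$ of the position of $a(s)$ on the line of $\xi$, by Lemma \ref{l.blocks}. Extend the path of Step 1 to this $A_i$, and do the same on the line of $\eta$. These paths are our rungs. Their ends move monotonically with $s$, by one edge at each tick. Where several ticks have the same height, we insert intermediate rungs.

If the strip between two generic heights lies in a block, the two rungs bound a product of at most seven conjugates of star loops. So each remaining interval gives a ladder. Its loop differs from the loop around the strip by at most six conjugates of simple star loops.

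The \emph{trace} of $Q$ is the list of all ticks of $\xi$ and $\eta$, ordered by height, with a fixed rule for ties. We read it as a word whose letters are the $G$-orbits of pairs of consecutive ticks. Let $r$ be the part of the trace that belongs to our ladder. Each letter contributes one edge to one side, according to its first tick; a last tick left over gives a separate short ladder. Fewer than $C$ consecutive ticks of $r$ belong to the same side, because rungs are short. Give the letters of the two kinds the successive weights
\[
(C,1),\ (C,2),\ \dots,\ (C,C),\ (C/2,C),\ \dots,\ (1,C).
\]
This gives all of (L1) except tameness.

\medskip
\emph{Step 3: the word $r$ is tame.}
There are few orbits of ticks, by Lemma \ref{l.language}. The rectangles of $\cS$ that have a given tick share an interior point, so they lie on one $\cS$-line. They form an interval of that line, since each of their sides moves monotonically. As $G$ acts freely on $\cS$, a given $Q$ is the last rectangle of this interval for few ticks.

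If $Q'$ is a successor of $Q$, the ticks of one corner that are common to $Q$ and $Q'$ form an interval in both lists. Call the following heights of $Q$ \emph{critical}:
\begin{itemize}
\item those of its horizontal cutting segments;
\item those of the ticks for which $Q$ is the last rectangle;
\item those of the ticks of $Q$ or $Q'$ that are adjacent to one of these common intervals.
\end{itemize}
There are few critical heights, and each carries few ticks.

Consider a part of a trace that contains ticks of both kinds and of two different heights. If its range of heights contains no critical height, it is also a part of the trace of a successor. This cannot go on forever, since the heights of successors shrink to zero. Hence every subword of $r$ with more than $C$ letters occurs in some trace across a critical height.

Modulo $G$, there are few such places. Each of them accounts for at most $Kn$ windows of length $n$, and for few runs of a given period. So $r$ is tame for every weighting.

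\medskip
\emph{Step 4: conditions (L2) and (L3).}
Suppose that two positions have the same window of radius $n_0$. After translating, we have two rectangles of $\cS$ that share this part of their traces. Their rungs have the same ends, and we may take them at the same height $s$. The two curves differ by two closed curves, which lie in the attached blocks that reach the height $s$. So the two rungs bound a product of at most eight conjugates of star loops. We may therefore choose one rung for each window and insert it at every occurrence. This gives (L2).

Now suppose that along a subword of $r^0$, the first side follows a line of a periodic point $\delta$, with period at most $n$. Within $Kn$ of the start, two windows of length $8n$ are equal. So some $g\ne1$ carries the ticks of one to the ticks of the other. It carries a full period of the line of $\delta$ into that line and preserves frames, so it is a power of $h_\delta$. It also carries a rectangle of the second side to another one, so it fixes a point $\delta'$ of that rectangle.

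The same argument near the end of the subword gives a point $\delta''$. The rectangles containing $\delta'$ and $\delta''$ are comparable, so $\delta'=\delta''$ by (P1). Between them, the second side follows a line of $\delta'$. By (P2), $h_\delta$ preserves this line. So $h_\delta$ shifts both lists of ticks and preserves the order of their heights. It shifts the line of $\delta$ by one or two periods. This gives (L3).
\end{proof}

\section{Placements and the proof of Theorem C}\label{s.placements}
Let $\Phi_1,\Phi_2$ be flows on $M_1,M_2$, with groups $G_1,G_2$ and planes $\cP_1,\cP_2$. Let $\cR$ be a Markovian family in $\cP_1$, with graphs $Y$ and $H$, and let $\cS$ be a Markovian family in $\cP_2$.

\begin{defi}\label{d.placement}
A \emph{placement} of $\cS$ in $\cP_1$ consists of a homomorphism $\alpha:G_2\to G_1$ and an $\alpha$-equivariant assignment of a rectangle $f(Q)\subset\cP_1$ to each $Q\in\cS$, with an identification of the frames of $Q$ and $f(Q)$. We require that $f(Q)\preceq f(Q')$ along every edge, compatibly with frames. We also require that the images of the successors of $Q$ divide $f(Q)$ into tiles in the same order as in $Q$, and likewise for predecessors.
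\end{defi}

\begin{proof}[Proof of Theorem C]
An orbital equivalence gives placements in both directions. Conversely, we first show that any placement gives a branched covering of flows.

Consider a family of transverse rectangles in the universal cover of a flow, finite modulo the group. If an orbit meets $E$, and meets $E'$ a long time later, then uniform contraction along the leaves excludes $E'\preceq E$ (see \cite[Section 3.2]{Ia}). By properness, an orbit meets boundedly many of these rectangles in a bounded time. Hence, for any chain $E_0\prec\dots\prec E_n$, the time from $E_0$ to $E_n$ along a common orbit tends to $+\infty$ with $n$, uniformly. In particular, infinite chains intersect in segments.

Apply this to lifts of the rectangles $f(Q)$. The nested subdivisions of $Q$ and $f(Q)$ define a homeomorphism $Q\to f(Q)$ that preserves both foliations. These maps agree on tiles. By Lemma \ref{l.basic}(3) they agree outside $\Gamma(\cS)$, and by continuity they agree everywhere. We get an equivariant map $f:\cP_2\to\cP_1$ that is a local homeomorphism outside $X(\cS)$. At a point of $X(\cS)$, it sends consecutive quadrants to consecutive quadrants. So near any point $x$ it is a branched covering of degree $p(x)/p(f(x))$, where $p$ is the number of prongs.

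We now follow Barbot's argument (\cite{Ba}, see also \cite[Section 2]{Ia}). A partition of unity lifts $f$ to an equivariant map between the universal covers. Apply the observation above to lifts of the rectangles of $\cS$ and to their images. It shows that the ends of every long enough orbit segment are sent to points in the positive order. Averaging along orbits then makes the map an increasing homeomorphism on each orbit. We obtain a surjective map $F:M_2\to M_1$ that sends orbits to orbits and is a covering, branched at most along singular orbits of $\Phi_2$.

Let $F':M_1\to M_2$ come from the other placement. The preimage of a singular orbit under $F\circ F'$ is a non-empty union of singular orbits. So $F\circ F'$ permutes the finitely many singular orbits. It does not increase numbers of prongs, so it preserves them. Hence it is an unbranched covering.

Suppose that its degree is greater than one. A closed orientable irreducible 3-manifold that covers itself non-trivially is finitely covered by a torus bundle or by a product $\Sigma\times S^1$ (\cite{WW,YW} and geometrization). Apply this to the orientation cover of $M_1$. By \cite{BaFe}, a pseudo-Anosov flow on a Seifert manifold is a geodesic flow up to finite covers, which excludes products. By the same paper, a pseudo-Anosov flow with virtually solvable group is the suspension of a toral automorphism. This contradicts our hypothesis. So the degree is one, and $F,F'$ are orbital equivalences.
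\end{proof}

We next translate placements into equations. A \emph{system} has finitely many unknowns, each with prescribed endpoints in $H$ and a prescribed pair of signs. Its \emph{equations} are closed words in the unknowns, the edges of $H$ and their inverses. A \emph{solution} assigns to the unknowns directed paths, with these endpoints and signs, so that every equation lifts to a closed path in $Y$.

\begin{prop}\label{p.system}
The two geometric types with cycles determine a class of systems of size at most $K$, recognizable in polynomial time, with the following properties.
\begin{enumerate}
\item Every solution of one of these systems defines a placement of $\cS$. If the values have length at most $\ell$, the images of the points of $\Gamma(\cS)$ have period at most $K(\ell+1)$.
\item If the flows are orbitally equivalent, then for a suitable family $\cS'$ without hinges, one of these systems has a solution with values in $\cL(\cR,\cS')$ for which every equation is a tame loop.
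\end{enumerate}
\end{prop}
\begin{proof}
A system of the class specifies the following data.

First, it specifies a vertex of $H$ for each orbit of rectangles of $\cS$, and a word for each orbit of edges. The images of the corner loops and cycles of $\cS$ are equations. By Lemma \ref{l.loops}, a solution defines a homomorphism $\alpha$ and an equivariant map $j:\cS\to\cR$.

Second, it specifies equivariantly a line of $Y$ for each corner of each tile. A line is given by one or several \emph{descriptions} $(A,u,v,w)$. Here $A$ is a vertex, located by a word starting at some $j(Q)$. The words $u,v,w$ are directed, and each of $u,w$ contains an explicit edge. The line reads $\cdots uu$ before $A$ and $vww\cdots$ after $A$. To express that two descriptions have the same future, we use a new unknown $p$ and the two equations $Avp=A'v'$ and $wp=pw'$. Conversely, if two futures agree and $w,w'$ are primitive, such a $p$ exists, up to exchanging the descriptions. Equality of pasts is expressed in the same way. Lines with the same past and the same future are equal.

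Third, take a side of some $Q\in\cS$, say an unstable one. Let $\xi_1,\xi'_1,\dots,\xi_k,\xi'_k$ be the corners of the successive horizontal tiles along it. We impose the following conditions.
\begin{enumerate}
\item[(a)] All their lines have the same past.
\item[(b)] The lines of $\xi'_i$ and $\xi_{i+1}$ define the same point. This means that they are equal, or that they separate along adjacent edges and then follow the two extreme paths along the cutting segment. These extreme paths have short explicit descriptions.
\item[(c)] The lines of $\xi_i$ and $\xi'_i$ define distinct points, in an order independent of $i$. This is expressed by descriptions that display the edges where the lines separate and, if these edges are adjacent, a later edge that is not extreme.
\end{enumerate}
The prescribed signs give the frames needed for (b) and (c). Finally, we require that the two tiles containing a given corner of $Q$ have the same line there.

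In a solution, the four sides of $Q$ give a simple closed curve made of two stable and two unstable segments. By the Euler--Poincar\'e formula, it bounds a rectangle $f(Q)$. The four points of a tile $Q\cap Q'$ span a horizontal subrectangle of $f(Q)$ and a vertical subrectangle of $f(Q')$. By (b) and (c), we have a placement. This proves (1).

For (2), identify the two planes by an orbital equivalence. Let $\cS'$ be the family of tiles of $\cS$, cut along its hinges. Give each corner its true line. Take $j(Q)$ on the line of a corner of $Q$, and take all connecting words to be paths of curves running along sides of tiles. All values then lie in $\cL(\cR,\cS')$, and each equation is the loop of a closed curve with few germs.

Every side that we use lies on a periodic leaf. By Lemmas \ref{l.loops} and \ref{l.simple}, a closed curve running along the leaves of one periodic point has a tame loop. The boundary of a tile is a product of such curves and of few boundaries of rectangles of $\cS'$. So its loop is tame, by Proposition \ref{p.rectangle}. The same then holds for closed curves along the boundary and the cutting segments of one $Q$.

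The equations of the second and third kinds are products of few of these curves. An equation of the first kind comes from a loop in the star of some $\gamma\in\Gamma(\cS)$. Every tile of this loop has a side on a leaf of $\gamma$. So, modulo few of the previous curves, its curve runs along the leaves of $\gamma$.
\end{proof}

\section{Solving systems one scale at a time}\label{s.solving}

\begin{prop}\label{p.solve}
There is a nondeterministic procedure, using space at most $K$ on systems of size at most $K$, with the following properties.
\begin{enumerate}
\item Every system that it accepts has a solution whose values have length at most $2^{2^K}$.
\item It accepts every system that has a solution as in Proposition \ref{p.system}(2).
\end{enumerate}
\end{prop}

\subsection{The procedure}
The procedure stores one system $\mathcal E$ of size at most $K$. It performs any number of reductions, followed by a final check.

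In a \emph{reduction}, it guesses a new system $\mathcal E'$ and replaces each unknown of $\mathcal E$ by a short directed word in the edges and the new unknowns, respecting endpoints and signs. It then guesses short expressions of the old equations as products of conjugates of the new ones and their inverses. It verifies these expressions and forgets $\mathcal E$. Every solution of $\mathcal E'$ gives a solution of $\mathcal E$.

In the \emph{final check}, it guesses values of length at most $2^K$ for the unknowns. Each value is given by few \emph{phrases}, a phrase being a copy of an earlier subword followed by one letter. Any letter of such a word can be computed in polynomial space. The procedure checks that the values are directed paths with the right endpoints and signs. It then checks that each equation is the loop of a ladder, by guessing the rungs one after another.

This requires certifying that a short loop is elementary. To do so, guess a van Kampen diagram with at most ten faces, labelled by closed paths in the quotients of the stars. An interior arc of the diagram is a path in the fibre product over $H$ of two such quotients. It may be long. But the only requirement is that $\chi$ vanish on each face, so only the ends of the arc and its edge multiplicities matter. Once the connected supports of the arcs have been guessed, this is an integer linear program of polynomial size. Such programs are solved in NP.

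A shortest accepting computation never repeats a system. So it has at most $2^K$ reductions, and each multiplies lengths by at most $K$. This proves Proposition \ref{p.solve}(1).

\subsection{Proof of Proposition \ref{p.solve}(2)}

\emph{Step 1: words and correspondences.}
Call \emph{base words} the values of the unknowns and the sides of the ladders given by tameness. For each equation, a van Kampen diagram pairs off its letters and those of its ladder loops along few arcs. Each arc identifies two equal subwords, and we regard it as one more tame ladder. \emph{Mark} the ends of all these subwords and of all words. Mark also every position of a subword that is paired with explicit edges, and treat its letters as constants. The equations now follow formally from the equations of few tame ladders.

We have few tame weighted words: the base words, and the words $r^j$ of the ladders. They are linked by few \emph{correspondences} $\phi$: the maps $f_1$ and $f_2$, and the identity maps $r^j\to r^{j+1}$. Each correspondence is a substitution, changes lengths $\ge n_0$ by a factor at most $K$, and satisfies (L3).

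\medskip
\emph{Step 2: cuts.}
Let $n=2^k$, where $k\ge k_0=\log_2n_0$. A run is \emph{long} if its period $\pi$ is at most $n$ and its length is at least $4n$. Two long runs overlap in less than $2n$. The \emph{ruler} of a long run is the set of its positions whose distance from its start is a multiple of $2^i\pi$, where $n/2<2^i\pi\le n$.

There are few distinct long runs. Indeed, apart from the runs near the end of the word, each period gives $n$ windows of length $3n$ in which a run stops in the last third. Different periods give different windows. So there are few periods, and each has few runs.

In each word, call a window \emph{special} if it has two extensions to the right or is a suffix of the word. There are at most $Kn$ windows of length $8n$. So we can choose $m\in[4n,8n)$ for which few windows of length $m$ are special. Let $M'_k$ consist of:
\begin{itemize}
\item the marked positions;
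\item the rulers of the long runs;
\item the right ends of the special windows of length $m$ that have no period $\le n$.
\end{itemize}

Every interval of length $n$ contains few points of $M'_k$. Also, the gaps of $M'_k$ are at most $Kn$. Indeed, among $Kn+1$ consecutive windows of length $m$, two are equal. If none were special, the word would continue periodically forever. A special window gives either a point of $M'_k$ or a long run.

Let $M_{k_0-1}$ be the set of boundaries between the original letters. Define $M_k$ by moving each point of $M'_k$ to the nearest point of $M_{k-1}$ at or before it. The points of $M_k$ are the \emph{$k$-cuts}. The sets $M_k$ are nested and contain the marked positions. Summing a geometric series, we see that their gaps are at most $Kn$, and that every interval of length $n$ contains few $k$-cuts.

\medskip
\emph{Step 3: counting.}
The \emph{view} of radius $\rho n$ of a position is the window of that radius, together with the marked positions in it and the rulers, labelled by their periods. The view determines the $j$-cuts for all $j\le k$ within radius $(\rho-K)n$. To see this, note that a run carrying a ruler at a smaller scale either has a visible start or is long at scale $n$. In the second case, its smaller ruler is a subdivision of the one that we see.

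We use twice the following \emph{sparseness principle}. Suppose that there are at most $Kn$ views of each radius up to $Kn$. Consider a set of positions that can be recognized from views and has few points in each interval of length $n$. Then the points of this set have few views of each such radius. Indeed, moving the centre by $0,\dots,n-1$ turns each of these views into $n$ slightly larger views, and each larger view arises in few ways. The same applies to windows and to pairs of views.

\smallskip
\noindent\textbf{Claim.} \emph{For $\rho\le K$ and every correspondence $\phi$, there are at most $Kn$ pairs formed by the views of radius $\rho n$ of $t$ and $\phi(t)$.}
\smallskip

We may ignore the $Kn$ positions $t$ for which $t$ or $\phi(t)$ is within $Kn$ of a marked position. Let $W$ be the window of radius $\rho'n$ around $t$, where $\rho'\le K$ is much larger than $\rho$. It determines a window $W'$ of radius $\rho'n/K$ around $\phi(t)$. There are at most $Kn$ choices for $W$.

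The ruler of a long run is determined if its start is visible. It is determined up to few choices if its end is visible. At most one long run reaching the central part of a window has an invisible start. This settles the case where neither $W$ nor $W'$ lies inside a long run. If only $W$ does, then $W$ and its ruler are determined by the period and by the position of $t$ modulo $2^i\pi$. This again gives at most $Kn$ pairs.

Finally, suppose that $W'$ lies in a long run $u'$. By (L3), the view of $t$ lies well inside a run $u$ of period $\pi\le Kn$, and $\phi$ sends this period to one or two periods of $u'$. Both runs are long at some scale between $n$ and $Kn$, so there are few choices for them as words.

We also need their relative position. Few occurrences of $u$ start within $Kn$ of an end of the word. For the others, (L3) shows that $u'$ stops within $Kn$ of the image of the start of $u$. So the relative position is read in a window of radius $Kn$ around the start of $u$. By the sparseness principle, there are few such windows.

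For each relative position, shifting $t$ by $2^l\pi$ preserves both views, provided that $l$ is at least the exponent $i$ of each ruler. We can choose such an $l$ with $2^l\pi\le Kn$. This proves the Claim.

By the sparseness principle, few pairs of views occur when $t$ is a $k$-cut. For the same reason, the $k$-cuts of each word have few views.

\medskip
\emph{Step 4: the systems.}
A \emph{$k$-piece} is a subword between two consecutive $k$-cuts. For a $k$-cut $t$ and a correspondence $\phi$, the \emph{$k$-prefix} at $\phi(t)$ is the subword that goes from the last $k$-cut at or before $\phi(t)$ up to $\phi(t)$. The \emph{type} of a piece or prefix is its word, together with all its $j$-cuts for $j\le k$.

The system $\mathcal E_k$ has one unknown for each type in a base word. It has two unknowns for each type in a word $r^j$, which stand for its images under $f_1$ and $f_2$. There are two kinds of equations.
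\begin{itemize}
\item For a correspondence $\phi$ and a $k$-piece $[t,t']$, the image of this piece is a product of $k$-pieces, corrected by the prefixes at $\phi(t)$ and $\phi(t')$. For $r^j\to r^{j+1}$, we write this identity once for $f_1$ and once for $f_2$.
\item For a $k$-piece of $r^0$, its two images and the rungs at its two ends form a closed loop.
\end{itemize}
These equations are short. By (L2) and Step 3, there are few of them. So $\mathcal E_k$ has size at most $K$, independently of $k$.

For $k$ large, the only cuts are the marked positions. By Step 1, the given system then reduces to $\mathcal E_k$.

For $k>k_0$, the type of a $k$-piece determines its decomposition into few $(k-1)$-pieces. A $k$-prefix decomposes into few $(k-1)$-pieces and one $(k-1)$-prefix. After this substitution, the equation of a $k$-piece is a product of conjugates of the equations of its $(k-1)$-pieces. So $\mathcal E_k$ reduces to $\mathcal E_{k-1}$.

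Finally, the values of the unknowns of $\mathcal E_{k_0}$ are words of $\cL$ of length at most $2^K$, and its equations are loops of ladders. Parse each value greedily into phrases. A subword that contains a complete phrase is a first occurrence. So, by Lemma \ref{l.language}, few phrases have length in any given interval $[l,2l)$. Hence there are few phrases in all, and $\mathcal E_{k_0}$ passes the final check.\qed

\section{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
We first cut the two families so that they satisfy the corner condition.

A flow is the suspension of a toral automorphism exactly when it has no singular orbit and has a global cross-section. By Fried's criterion \cite{Fr}, a cross-section exists exactly when some class in $H^1(M;\mathbb Q)$ is positive on every directed cycle of $H$. By Lemma \ref{l.loops}, this is a linear program. If exactly one of the two flows is such a suspension, we answer no.

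Suppose that neither is. In each of the two directions, guess a system from Proposition \ref{p.system} and run the procedure of Proposition \ref{p.solve}. If the flows are orbitally equivalent, both runs can accept. If both accept, there are placements in both directions, and the flows are orbitally equivalent by Theorem C. Savitch's theorem \cite{Sa} makes this test deterministic, still in polynomial space.

Suppose finally that both flows are suspensions. We must decide whether their monodromies are conjugate in $\mathrm{GL}_2(\Z)$. We reduce this to the previous case. The determinants and the signs of the eigenvalues are read from the signs of the types. Two monodromies of determinant $-1$ are conjugate exactly when their squares are conjugate and their unstable eigenvalues have the same sign. So, passing to orientation covers, we may assume that both manifolds are orientable.

In each flow, choose a periodic orbit of degree one over the circle. Its lines have short period, since every directed cycle has positive degree. Cut the family along this orbit. Let $\mu$ be its meridian, and let $\lambda$ be the slope traced by a separatrix. The Dehn--Goodman--Fried surgeries of slopes $2\mu\pm\lambda$ give pseudo-Anosov flows $\Phi_i^\pm$ with exactly one singular orbit, which has four prongs \cite[Section 3.4]{Ia}.

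These surgeries do not change the flow in the complement of the orbit. So $\Phi_i^\pm$ has a Markovian family with the same geometric type. Its new cycle runs twice along the old one and then along one period of a line, forwards or backwards.

If the monodromies are conjugate, we may assume that the conjugacy matches the chosen fixed points, after composing with a translation. Then $\Phi_1^+$ is orbitally equivalent to $\Phi_2^+$ or to $\Phi_2^-$. Conversely, such an equivalence matches the two singular orbits. It therefore identifies the two punctured torus bundles, with their positive fibred classes, and the monodromies are conjugate. The previous case applies to these singular flows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that the flows are not suspensions of toral automorphisms. Propositions \ref{p.system} and \ref{p.solve} give a placement of $\cR_2$ in which the boundary periodic points have images of period at most $2^{2^K}$. By Theorem C, this placement is induced by an orbital equivalence. The preliminary cutting changes periods by a factor at most $K$.

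For suspensions, any orbital equivalence works. By Lemma \ref{l.loops} and Cramer's rule, the degree over the circle is represented by a cocycle with values at most $2^K$. So the boundary periodic orbits of $\cR_2$ have degree at most $2^K$. Every directed cycle of the graph of $\cR_1$ has positive degree, so a closed directed path of degree $d$ has length at most $Nd$.
\end{proof}

\end{document}
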